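\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Mb}{\overline M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\by}{{\mathbf y}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
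\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Gromov--Witten classes of abelian schemes]{Fourier--Mukai invariance of the Gromov--Witten classes of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14N35, 14K10, 11F27, 11F46}
\keywords{Abelian schemes, Gromov--Witten classes, theta series, holomorphic anomaly, Chow groups}

\begin{abstract}
We regard the Gromov--Witten classes of an abelian scheme, summed over all curve classes, as a cohomology-valued function on the complexified ample cone. In every genus this function has a canonical nearly holomorphic completion. We show that the completion is covariant under all isometries $A\times\hat A\to A'\times\hat A'$, the symmetries which underlie Fourier--Mukai equivalences. We also prove that the virtual classes of the $k$-th fibre power of a principally polarized abelian scheme vanish in the rational Chow groups for $k\geq 3$ and positive genus. For these $k$ this settles Oberdieck's Siegel modularity conjecture.
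\end{abstract}

\maketitle

\begin{center}\textsc{Contents}\end{center}

1. Introduction

2. Stable maps and periods

3. The theta form associated to an abelian scheme

4. Behaviour along the boundary

5. Main Theorem

6. Appendix: a vanishing theorem for fibre powers

7. References

\section{Introduction}

Suppose $S$ is a smooth connected separated Deligne--Mumford stack of finite type over $\C$, and $A\to S$ is a polarizable abelian scheme of relative dimension $h\geq 1$. Write $A^n$ for the fibre power over $S$. Let $n\geq 1$ and $2g-2+n>0$. The virtual class of the space $\Mb_{g,n}(A/S,\beta)$ of stable maps of degree $\beta$ to the fibres pushes forward to a class
$$
\cC_{g,n,\beta}\in H^*(\Mb_{g,n}\times A^n,\C).
$$
For $\omega$ in the complexified relative ample cone $\cK_A$, we call
$$
\cC^A_{g,n}(\omega):=\sum_\beta e^{2\pi i\omega(\beta)}\,\cC_{g,n,\beta}
$$
the \emph{Gromov--Witten series} of $A$.

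Mirror symmetry predicts that such a series, after a non-holomorphic correction \cite{BCOV}, is invariant under derived equivalences. By Polishchuk \cite{Po} and Orlov \cite{Or}, two abelian varieties are derived equivalent exactly when there is an \emph{isometry} $A\times\hat A\to A'\times\hat A'$. Isometries act on the complexified ample cones by fractional linear transformations \cite{GLO}. In general they move the large volume limit, so the prediction is not a comparison of individual classes.

Oberdieck \cite{Ob} has made the prediction precise for the universal principally polarized abelian variety $\mathcal X\to\cA_h$. His first two conjectures say that the series is a quasimodular form for $SL_2(\Z)$ and satisfies an explicit holomorphic anomaly equation. The third says that the series of $\mathcal X^k\to\cA_h$ is a Siegel quasimodular form of genus $k$, with an anomaly equation which is left unspecified. All three are stated in the rational Chow groups.

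Here is what has been established. For an elliptic curve, quasimodularity of the numerical invariants is due to Dijkgraaf \cite{Di}, Kaneko--Zagier \cite{KZ} and Okounkov--Pandharipande \cite{OkPa}. Oberdieck and Pixton \cite{ObPi} proved it for the cohomology classes, together with the anomaly equation. For $g=1$ and arbitrary $h$ one recovers a conjecture of Greer and Lian \cite{GL}, which Iribar L\'opez \cite{IL} proved after tautological projection. A related cohomological statement is in \cite{GLS}. The main result of \cite{Ob} is the case $g=2$, $k=1$, again after tautological projection. A conditional result for $h=2$ is announced there.

We treat an arbitrary abelian scheme, with all of its K\"ahler parameters and all isometries.

\begin{theorem}\label{th1}
The series $\cC^A_{g,n}(\omega)$ converges on $\cK_A$. It is the constant term of a polynomial $\widehat\cC^A_{g,n}(\omega)$ in $(\im\omega)^{-1}$ with holomorphic coefficients, determined by the anomaly equation \eqref{hae}. For every isometry $\gamma:A\times_S\hat A\to A'\times_S\hat A'$,
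$$
j^*\,\widehat\cC^{A'}_{g,n}(\gamma\omega)=\det(j)^{g+n-1}\,\widehat\cC^{A}_{g,n}(\omega).
$$
Here $j:H_1(A_s,\C)\to H_1(A'_s,\C)$ is the factor of automorphy of $\gamma$ at $\omega$ (Lemma \ref{isometry}).
\end{theorem}

In particular the Gromov--Witten classes of $A$ determine those of the dual abelian scheme $\hat A$, in all genera. Taking $A'=A$ gives the following.

\begin{corollary}\label{cor1}
Suppose $A$ is principally polarized. Let $R=\mathrm{End}(A/S)$, with its Rosati involution. Then $\widehat\cC^A_{g,n}$ is a nearly holomorphic vector-valued modular form for the unitary group of the form $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ over $R$. In particular, the three conjectures of \cite{Ob} hold in cohomology.
\end{corollary}

Real and quaternionic multiplication give nonzero modular forms in several variables in this way (\S\ref{principal}). For the fibre powers, on the other hand, modularity turns out to hold for a degenerate reason, and this can be seen in the Chow groups.

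\begin{theorem}\label{th2}
Suppose $A$ is principally polarized, $k\geq 3$ and $g\geq 1$. Then the virtual class of $\Mb_{g,n}(A^k/S,\beta)$ is zero in the rational Chow group, for every $\beta$.
\end{theorem}

In genus $0$ the series is constant. So for $k\geq3$ Oberdieck's third conjecture holds in its original form. We do not prove the Chow-valued conjectures for $k=1,2$.

Theorem \ref{th1} is proved by writing down a differential form. The stable maps are the zeros of a section on a space of homotopy classes of maps. We pull back the Thom form of Mathai and Quillen \cite{MQ} and sum over the homotopy classes. The result is a theta series of the kind introduced by Kudla and Millson \cite{KM}; the link with Thom forms is due to Garc\'ia \cite{Ga1} and Branchereau \cite{Br}. Poisson summation turns it into a sum over $H_1(A\times\hat A)^g$, on which the isometries act visibly. This is the mechanism of T-duality in string theory \cite{Na}.

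The Hodge metric is singular along the boundary of $\Mb_{g,n}$, and for this reason the class of the form is not the Gromov--Witten series. We compute the discrepancy as a residue, in the spirit of \cite{BCOV}. Boundary terms of Kudla--Millson forms have been studied in other settings in \cite{FM} and \cite{Ga2}.

Theorem \ref{th2} depends only on \S 2 and is proved in the Appendix.

\section{Stable maps and periods}

\subsection{Invariant forms}\label{invariant}

Let $\Lambda$ be the local system of the groups $H_1(A_s,\Z)$, and $\Lambda^*$ its dual. Then $\Lambda_\R$ is the real bundle underlying $\Lie A$. Denote its complex structure by $J$, and extend $J$ linearly to $\Lambda_\C$. We write $\la y,\xi\ra=\sum y^\nu\xi_\nu$ for the pairing of a vector and a covector, always with the factors in this order.

Let $\NS(A)$ be the real vector space of flat alternating forms on $\Lambda$ which have type $(1,1)$ on every fibre. We view a form $\omega$ also as the map $m\mapsto\omega m:=\omega(m,\cdot)$. The domain $\cK_A$ consists of the $\omega\in\NS(A)_\C$ whose imaginary part satisfies $\im\omega(m,Jm)>0$ for real $m\ne0$. Throughout,
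$$
\kappa:=\im\omega .
$$
The \emph{degree} $\beta$ of a map $f:C\to A_s$ is the linear form $\omega\mapsto\omega(\beta)=\int_Cf^*\omega$.

Dually, let $\NS^*(A)$ be the space of flat skew maps $u:\Lambda_\R^*\to\Lambda_\R$ for which the form $\la Ju\xi,\xi'\ra$ is symmetric. These are the flat bivectors of type $(1,1)$. Inequalities between them refer to the symmetric forms. For example $\kappa^{-1}>0$.

Locally on $S$ we have flat coordinates $y_1,\dots,y_n\in\Lambda_\R/\Lambda$ on $A^n$. Call a form on $\Mb_{g,n}\times A^n$ \emph{invariant} if its coefficients do not depend on the $y_a$. It is then a form on $\Mb_{g,n}\times S$ with values in the exterior algebra of $(\Lambda_\C^*)^n$. The inclusion of the invariant forms is a quasi-isomorphism, as one checks locally on $S$. Averaging over the $y_a$ is a left inverse $\Av$, which therefore induces the identity on cohomology.

Let $\vol$ be the positive invariant form of volume one along the fibres of $A$, or of a power of $A$. The following operations on invariant forms are flat, so they act on cohomology.

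(i) A flat map $j:\Lambda_\C\to\Lambda'_\C$ gives the substitution $j^*:dy'_a\mapsto j\,dy_a$. Define $\det j$ by $j^*\vol(dy')=\det(j)\vol(dy)$ on a single factor.

(ii) An element $v\in\NS^*(A)$ gives the contraction $\iota_v^{(a)}$ in the variable $y_a$. It is normalized by $\iota_{\kappa^{-1}}\kappa=h$.

(iii) For a form $\alpha$ involving two further variables $y_+,y_-$, put
$$
\tr_v\alpha:=\int_{y_+,y_-}f_v\wedge\alpha,\qquad f_v:=\iota_v^{(+)}\vol(dy_+-dy_-).
$$

If $\theta$ is a principal polarization, $f_{\theta^{-1}}$ is the pullback of $\theta^{h-1}/(h-1)!$ by the difference map. This is the class of the dual Lefschetz correspondence used in \cite{Ob}.

\subsection{Isometries}

The first homology of $A\times_S\hat A$ is $\Lambda\oplus\Lambda^*$. It carries the complex structure $J(m,\mu)=(Jm,-\mu\circ J)$ and the symmetric form
$$
\big((m,\mu),(m',\mu')\big)=\la m,\mu'\ra+\la m',\mu\ra .
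$$
An \emph{isometry} is an isomorphism of abelian schemes $\gamma:A\times_S\hat A\to A'\times_S\hat A'$ which preserves this form.

\begin{lemma}\label{isometry}
Suppose $\gamma$ is an isometry and $\omega\in\cK_A$. There are a unique $\omega'=\gamma\omega\in\cK_{A'}$ and a unique flat isomorphism $j:\Lambda_\C\to\Lambda'_\C$, commuting with $J$, such that
$$
\gamma(b,\omega b)=(jb,\omega'jb)\qquad(b\in\Lambda_\C).
$$
For $(m,\mu)\in\Lambda\oplus\Lambda^*$ put $w=\mu-\omega m$ and $r=m-\frac i2\kappa^{-1}w$. Define $w',r'$ in the same way from $\gamma(m,\mu)$ and $\omega'$. Then $r'=jr$ and $w=w'\circ j$.
\end{lemma}

\begin{proof}
Put $e(b)=(b,\omega b)$. The image of $e$ is isotropic and stable under $J$, and
$$
\big(e(b),J\overline{e(b)}\big)=2i\,\kappa(b,J\bar b).
$$
For $b\neq0$ this is a positive multiple of $i$. The same expression vanishes identically on $\Lambda'^*_\C$. Hence the image of $\gamma e$ meets $\Lambda'^*_\C$ trivially and is the graph of a flat map $\omega'$. Isotropy, stability under $J$ and positivity of this graph say that $\omega'\in\cK_{A'}$.

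The last assertion follows from the identities $(m,\mu)=e(r)+\overline{e(r)}$ and $\la b,w\ra=((m,\mu),e(b))$.
\end{proof}

For example, take $A'=\hat A$ and $\gamma(m,\mu)=(\mu,m)$. Then $j=\omega$ and $\omega'=\omega^{-1}$.

\subsection{Period matrices}\label{periods}

For a stable curve $(C,p_1,\dots,p_n)$ put $\Sigma=\sum p_a$. Let $\F$ be the bundle on $\Mb_{g,n}$ with fibre $H^0(C,K_C(\Sigma))$, and $\E\subset\F$ the Hodge bundle. The rank of $\F$ is
$$
N:=g+n-1 .
$$

A \emph{chart} is the product of small polydiscs around a point of $\Mb_{g,n}$ and a point of $S$. The nodes $e$ of the central curve correspond to boundary divisors $D_e=\{t_e=0\}$. Put $\ell_e=-\frac1{4\pi}\log|t_e|^2$. In estimates we keep the arguments of the $t_e$ bounded.

On a nearby smooth curve let $\delta_e$ be the vanishing cycles, and $\delta_a$ the positive loop around $p_a$. Choose a symplectic system of cycles $\mathsf a_j,\mathsf b_j$ ($j\leq g$) avoiding $\Sigma$. For $a<n$ let $\mathsf a_{g+a}=\delta_a$, and let $\mathsf b_{g+a}$ be a path from $p_n$ to $p_a$ missing the first $2g$ cycles. The lattice $L\subset H_1(C-\Sigma,\Z)$ spanned by $\mathsf a_1,\dots,\mathsf a_N$ contains all the $\delta_a$. We choose the cycles so that it also contains the $\delta_e$.

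An $N$-tuple $m=(m_j)$ defines a linear function on $L$, with values $m(\delta)$. Call it \emph{absolute} if all $m(\delta_a)$ vanish, that is, if $m_j=0$ for $j>g$.

We use the following classical facts (see \cite[Chapters I and III]{Fa}). The differentials $\phi_1,\dots,\phi_N$ dual to the $\mathsf a_j$ form a holomorphic frame of $\F$ on the whole chart. Let $Z=X+iY$ be the symmetric matrix with $Z_{jk}=\int_{\mathsf b_j}\phi_k$ for $j\geq k$. Divergent integrals are regularized using local coordinates $z_a$ at the $p_a$. Then
\begin{equation}\label{nilp}
Z=Z^0+\sum_e\frac{\log t_e}{2\pi i}\,\delta_e\otimes\delta_e
\end{equation}
with $Z^0$ holomorphic on the chart. By the bilinear relations, $Y$ is the matrix of the hermitian form
$$
\lim_{\rho\to0}\Big(\frac i2\int_{C-\bigcup\{|z_a|<\rho\}}\phi\wedge\overline{\phi'}
+\frac{\log\rho}{2\pi}\sum_a\int_{\delta_a}\phi\ \overline{\int_{\delta_a}\phi'}\Big).
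$$
At the centre, $\im Z^0$ is positive on the common kernel of the $\delta_a$ and $\delta_e$, where it is the Hodge form of the normalization. After shrinking the chart we therefore have, for absolute $m\in\Lambda_\R^N$,
\begin{equation}\label{lower}
\|m\|^2:=\sum_{j,k}Y_{jk}\,\kappa(m_j,Jm_k)\ \geq\ c\Big(|m|^2+\sum_e\ell_e|m(\delta_e)|^2\Big).
\end{equation}
Here and below $c$ denotes a positive constant, and $|\cdot|$ a fixed euclidean norm.

Replacing $z_a$ by $\lambda z_a$ adds $\frac1{2\pi}\log|\lambda|\,\delta_a\otimes\delta_a$ to $Y$. Choose smooth metrics on the cotangent lines, with Chern forms $\psi_a$. Then
\begin{equation}\label{Ytilde}
\widetilde Y:=Y-\frac1{4\pi}\sum_a\log\|dz_a\|^2\ \delta_a\otimes\delta_a
\end{equation}
is a globally defined hermitian form on $\F$ over $M_{g,n}$. Since finitely many polydiscs cover $\Mb_{g,n}$, we can rescale the metrics so that $\widetilde Y$ is positive definite.

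Finally, let $\cZ=X\otimes1+Y\otimes J$. It acts on $\Lambda_\R^N$ and on $\Lambda_\C^N$.

\subsection{Stable maps as a zero locus}

Put $W=\Mb_{g,n}\times A^n$ and $V=\F^\vee\otimes\Lie A$. The fibre of $V$ is $H^1(C,\cO(-\Sigma))\otimes\Lie A$.

Let $\cE\to W$ be the space of homotopy classes, relative to $\Sigma$, of continuous maps $f:C\to A_s$ with $f(p_a)=y_a$. Its fibres are torsors under $H^1(C,\Sigma;\Lambda)$. A class deforms uniquely to nearby points of $W$, and distinct classes stay distinct. So $\cE$ is a Hausdorff complex orbifold, locally isomorphic to $W$. Let $\cE_\beta$ be the part of degree $\beta$.

In a chart, lift the $y_a$ to $\Lambda_\R$ and put $\by=(0,\dots,0,y_1-y_n,\dots,y_{n-1}-y_n)\in\Lambda_\R^N$. Over a smooth curve, a point of $\cE$ is given by its periods
$$
\int_{\mathsf a_j}df=m_j,\qquad\int_{\mathsf b_j}df=l_j+\by_j ,
$$
with $m,l\in\Lambda^N$ and $m$ absolute. It extends across those $D_e$ for which $m(\delta_e)=0$.

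Let $s$ be the section of $V$ over $\cE$ given by the image of $[df]\in H^1(C,\Sigma;\Lie A)$. In the frame dual to the $\phi_j$,
\begin{equation}\label{section}
s=l+\by-\cZ m,\qquad\omega(\beta)=\la l,\omega m\ra,\qquad
\kappa(\beta)=\|m\|^2+\la s,\kappa m\ra .
\end{equation}

\begin{lemma}\label{zero}
The section $s$ is holomorphic. Its zero scheme in $\cE_\beta$ is $\Mb_{g,n}(A/S,\beta)$, and it induces the usual obstruction theory relative to $W$.

Suppose $\varphi_c$ is a Thom form of $V$ supported in the unit ball of a smooth metric. Then the sum of $s^*\varphi_c$ over the fibres of $\cE_\beta\to W$ is a smooth closed form representing $\cC_{g,n,\beta}$.
\end{lemma}

\begin{proof}
The fibres of $A$ contain no rational curves, so a stable map has a stable source.

Work near a point of $\cE$, and lift the $y_a$ to holomorphic sections of $\Lie A$. Cover the curve by small open sets $U$, each marking lying in only one of them. Local lifts of $f$ to $\Lie A$ with the chosen values at the $p_a$ differ by a cocycle $x_{UU'}\in\Lambda$. Choose holomorphic maps $f_U:U\to\Lie A$ with the same values at the $p_a$. Up to sign, $s$ is the class of the cocycle
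$$
f_U-f_{U'}-x_{UU'}\ \in\ \cO(-\Sigma)\otimes\Lie A .
$$
Thus $s$ is holomorphic. After any base change, $s$ vanishes exactly when the $f_U$ can be corrected so as to glue to a map to $A$. This map is unique because $H^0(\cO(-\Sigma))=0$. On a square zero thickening, the same cocycle is the usual obstruction to extending the map. Hence the virtual class is the localized top Chern class of $(V,s)$. Its homology class is given by the pullback of the Thom class \cite[\S 14.1, \S 19.2]{Fu}.

It remains to see that the part of $\cE_\beta$ where $s$ is bounded is proper over $W$. There \eqref{lower} and \eqref{section} bound $|m|$ and the $\ell_e|m(\delta_e)|^2$. Since $m(\delta_e)$ is integral, $\cZ m$ is bounded, and so is $l$. Only finitely many pairs $(m,l)$ occur, and each stays away from the divisors $D_e$ across which it does not extend. The points over smooth curves are dense in $\cE$, so this proves properness.
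\end{proof}

\section{The theta form associated to an abelian scheme}

\subsection{Thom forms}

We recall the construction of \cite{MQ}, in a version whose exponent is linear in the metric. Put $d^c=\frac1{4\pi i}(\partial-\bar\partial)$, so that $dd^c\log|t|^2$ is the current of integration on $t=0$.

Suppose $V$ is a holomorphic vector bundle with an oriented real local frame. Adjoin to the differential forms odd variables $\zeta_\nu$, which transform as the components of a covector, and even variables $\xi_\nu$ with
$$
d\zeta_\nu=2\pi i\,\xi_\nu,\qquad d\xi_\nu=0 .
$$
Let $\int D\zeta$ extract the top coefficient in $\zeta$. We normalize it so that $\int D\zeta\,e^{\la ds,\zeta\ra}$ is the volume form of the frame, $s$ being the fibre coordinate.

For expressions which decay like a Gaussian in $\xi$, the operation $\iint:=\int d\xi\int D\zeta$ does not depend on the frame. Indeed the two Jacobians cancel, and a nilpotent translation of $\xi$ does not change the integral. It commutes with $d$, since $\int D\zeta$ kills derivatives with respect to $\zeta$.

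Write $\zeta=\eta+\bar\eta$, with $\eta$ complex linear and $\bar\eta$ antilinear. The operators $\partial,\bar\partial$ extend to the larger algebra by the rule $\bar\partial\eta=\partial\bar\eta=0$ in holomorphic frames.

View a hermitian form $H$ on $V^\vee$ as a real symmetric form. Then $H(\xi,\xi')=\la JU\xi,\xi'\ra$ with $U$ skew, and we put
$$
q_H=\tfrac12\la U\zeta,\zeta\ra .
$$
The part of $dd^cq_H$ which does not involve $\zeta$ is $-\pi H(\xi,\xi)$. For $H>0$,
\begin{equation}\label{thom}
\varphi_H:=\iint\exp\big(d\la s,\zeta\ra+dd^cq_H\big)
\end{equation}
is a closed form on $V$. It equals $e^{-\pi\|s\|^2}$ times a polynomial in $s$ and $ds$, where $\|s\|$ is the norm dual to $H$. By Fourier inversion its integral on each fibre is one. So it is a Thom form.

For $u\in\NS^*(A)$ and $V=\Lie A$ we write $q_u(\zeta)=\frac12\la u\zeta,\zeta\ra$. The normalization in \S\ref{invariant} gives
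\begin{equation}\label{contraction}
\iota_u\,e^{\la dy,\zeta\ra}=q_u(\zeta)\,e^{\la dy,\zeta\ra}.
\end{equation}

\subsection{The Hodge metric}

Return to $V=\F^\vee\otimes\Lie A$. In a chart we use the $\phi_j$ and a basis of $\Lambda$ as frame. Thus $\zeta=(\zeta_1,\dots,\zeta_N)$ and $\xi=(\xi_1,\dots,\xi_N)$ are tuples of covectors on $\Lambda$. The expression $\zeta(\delta_a)$ has a global meaning, given by the residue at $p_a$. For $u\in\NS^*(A)$ define, over $M_{g,n}\times S$,
$$
T_u:=dd^cq_{\widetilde Y\otimes u}-\frac1{4\pi}\sum_a\psi_a\,q_u(\zeta(\delta_a)).
$$
The next lemma is where the flatness of $u$ is used.

\begin{lemma}\label{flat}
For $\delta\in L$ we have
\begin{equation}\label{dq}
dq_u(\zeta(\delta))=2\pi i\la u\xi(\delta),\zeta(\delta)\ra,\qquad
d^cq_u(\zeta(\delta))=\tfrac i2\la Ju\xi(\delta),\zeta(\delta)\ra .
\end{equation}
Modulo the ideal generated by the components of the $\xi(\delta_a)$,
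$$
T_u\equiv\tfrac i2\,d\la\cZ u\xi,\zeta\ra .
$$
\end{lemma}

\begin{proof}
Put $P_{jk}=\la u\zeta_j,\zeta_k\ra=P_{kj}$. The dual of $\Lie A$ is a holomorphic subbundle of the flat bundle $\Lambda^*_\C$. Hence $\bar\partial\eta_j=\partial\bar\eta_j=0$ holds also in flat coordinates. As $u$ has type $(1,1)$, we have $\la u\eta_j,\eta_k\ra=\la u\bar\eta_j,\bar\eta_k\ra=0$. Therefore
$$
\partial P_{jk}=\la u\,d\eta_j,\bar\eta_k\ra-\la u\bar\eta_j,d\eta_k\ra .
$$
Adding $0=d\la u\bar\eta_j,\bar\eta_k\ra$ gives
$$
\partial P_{jk}=2\pi i\big(\la u\xi_j,\bar\eta_k\ra+\la u\xi_k,\bar\eta_j\ra\big).
$$
The same formula holds for $\bar\partial P_{jk}$ with $\eta$ in place of $\bar\eta$. Since $\bar\eta-\eta=i\,\zeta\circ J$, we get
\begin{align*}
dP_{jk}&=2\pi i\big(\la u\xi_j,\zeta_k\ra+\la u\xi_k,\zeta_j\ra\big),\\
d^cP_{jk}&=\tfrac i2\big(\la Ju\xi_j,\zeta_k\ra+\la Ju\xi_k,\zeta_j\ra\big).
\end{align*}
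This proves \eqref{dq}.

Next, $q_{Y\otimes u}=\frac12\sum Y_{jk}P_{jk}$, and $d^cY=-\frac1{4\pi}dX$ because $Z$ is holomorphic. It follows that
$$
d^cq_{Y\otimes u}+\frac1{8\pi}\,d\sum X_{jk}P_{jk}
=\frac i2\sum\la(X_{jk}+Y_{jk}J)u\xi_j,\zeta_k\ra .
$$
Applying $d$ gives $dd^cq_{Y\otimes u}=\frac i2d\la\cZ u\xi,\zeta\ra$.

Finally, the ideal in the statement is stable under $d$. By \eqref{dq} it contains $d$ and $d^c$ of each $q_u(\zeta(\delta_a))$. Since $\psi_a=-dd^c\log\|dz_a\|^2$, formula \eqref{Ytilde} gives $T_u\equiv dd^cq_{Y\otimes u}$.
\end{proof}

\subsection{Poisson summation}

Fix $\omega\in\cK_A$. By \eqref{lower} we can choose a positive hermitian form $H_0$ on $V^\vee$, smooth on all of $\Mb_{g,n}\times S$, with $H_0\leq\frac12Y\otimes\kappa^{-1}$ on absolute tuples. We consider the metrics
$$
H=\widetilde Y\otimes u+\sigma H_0
$$
in two ranges of the parameters:

\smallskip
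(a) $\sigma=0$ and $0<u<\frac32\kappa^{-1}$;

(b) $u=\varepsilon\kappa^{-1}$, with $0\leq\varepsilon,\sigma\leq1$ not both zero.
\smallskip

\noindent
Range (b) serves only to compare with the virtual class. In both ranges $H>0$, and $H\leq\frac32Y\otimes\kappa^{-1}$ on absolute tuples. Thus $|\la s,\kappa m\ra|\leq\sqrt{3/2}\,\|s\|\,\|m\|$. By \eqref{section},
\begin{equation}\label{gauss}
\big|e^{2\pi i\omega(\beta)}\big|\,e^{-\pi\|s\|^2}\leq e^{-c(\|m\|^2+\|s\|^2)}.
\end{equation}

Suppose $F$ is a polynomial in $\zeta,\xi$ whose coefficients are forms on $M_{g,n}\times S$. Define an invariant form on $M_{g,n}\times A^n$ by
$$
I(F):=\Av\sum e^{2\pi i\omega(\beta)}\iint
\exp\big(d\la s,\zeta\ra+T_u+\sigma\,dd^cq_{H_0}\big)\,F .
$$
The sum is over the fibres of $\cE\to W$. By \eqref{gauss} it converges locally uniformly with all derivatives. The exponent is closed, so $dI(F)=I(dF)$.

The \emph{theta form} is the closed form $\Theta_{g,n}(u,\sigma):=I(1)$. We write $\Theta_{g,n}(u)$ when $\sigma=0$.

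\begin{proposition}\label{poisson}
For absolute tuples $m\in\Lambda^N$ and $\mu\in(\Lambda^*)^N$ put
$$
w=\mu-\omega m,\qquad r=m-\tfrac i2uw .
$$
Then in any chart
\begin{equation}\label{dual}
I(F)=\sum_{m,\mu}e^{-2\pi i\la\cZ r,w\ra}\int D\zeta\;
e^{\la d(\by-\cZ r),\zeta\ra}\,\Big[e^{\sigma dd^cq_{H_0}}F\Big]_{\xi=w}.
\end{equation}
In particular
\begin{equation}\label{explicit}
\Theta_{g,n}(u)=\sum_{m,\mu}e^{-2\pi i\la\cZ r,w\ra}\,\vol\big(d(\by-\cZ r)\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $m$. By \eqref{section}, the integrand depends on $l$ only through the factor $e^{2\pi i\la l,\xi+\omega m\ra}$. The remaining factor $G(\xi)$ is a Gaussian times a polynomial. Shifting the contour and applying the Poisson formula gives
$$
\sum_{l\in\Lambda^N}\int e^{2\pi i\la l,\xi+\omega m\ra}G(\xi)\,d\xi
=\sum_{\mu\in(\Lambda^*)^N}G(\mu-\omega m).
$$
The coefficients of the term $\mu$ depend on the $y_a$ through the character $e^{2\pi i\la\by,\mu\ra}$. Hence $\Av$ retains exactly the absolute $\mu$. For these, $w$ is absolute and Lemma \ref{flat} applies:
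$$
\big[d\la\by-\cZ m,\zeta\ra+T_u\big]_{\xi=w}
=\la d(\by-\cZ r),\zeta\ra-2\pi i\la\cZ r,w\ra .\qedhere
$$
\end{proof}

\section{Behaviour along the boundary}

\subsection{Poincar\'e growth}

Call a form on the complement of the boundary \emph{$P$-bounded} if, in charts, it is bounded for the metric which is $|dt_e|^2/(|t_e|\ell_e)^2$ in the variables $t_e$ and euclidean in the others. A $P$-bounded form $\alpha$ is locally integrable and defines a current $[\alpha]$. If $d\alpha$ is also $P$-bounded, then $d[\alpha]=[d\alpha]$ \cite[Propositions 1.1 and 1.2]{Mu1}. One sees this by dominated convergence, using cutoff functions with uniformly $P$-bounded differentials.

\begin{lemma}\label{growth}
Suppose the coefficients of $F$ are smooth on $\Mb_{g,n}\times S$. Then $I(F)$ is $P$-bounded, uniformly for parameters in a compact subset of range {\rm(a)} or {\rm(b)}. In range {\rm(a)} the same holds for all derivatives of $I(F)$ along $S$ and with respect to $u$.
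\end{lemma}

\begin{proof}
Set $\varepsilon=1$ in range (a), and put
$$
Q=|w|^2+\sum_e\ell_e\big(|m(\delta_e)|^2+\varepsilon|w(\delta_e)|^2\big).
$$
The scalar exponent of a term of \eqref{dual} is $-2\pi i\la\cZ m,w\ra-\pi H(w,w)$, with $H$ extended bilinearly. Since $\im w=-\kappa m$, its real part is
$$
-2\pi\|m\|^2+\pi H(\kappa m,\kappa m)-\pi H(\re w,\re w).
$$
This is at most $-\frac\pi2\|m\|^2-\pi H(\re w,\re w)$, and hence at most $-cQ$ by \eqref{lower}.

The form $d\log t_e$ has Poincar\'e norm $O(\ell_e)$. By \eqref{nilp}, the norm of $d(\cZ r)$ is therefore $O(|r|+\sum\ell_e|r(\delta_e)|)$. The vectors $m(\delta_e)$ and $w(\delta_e)$ lie in fixed lattices, so their norms are bounded by a constant times their squared norms. Thus
$$
\ell_e|r(\delta_e)|=O\big(\ell_e|m(\delta_e)|+\varepsilon\ell_e|w(\delta_e)|\big)=O(Q).
$$
Each term of \eqref{dual} is bounded by $e^{-cQ}$ times a fixed polynomial in $Q$. As $Q\geq|w|^2$ and $w$ runs through a lattice, the sum is bounded.

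In range (a), each derivative along $S$ or with respect to $u$ contributes only a further factor $O(1+Q)$.
\end{proof}

So $[\Theta_{g,n}(u,\sigma)]$ is a closed current on $W$. In range (a), denote its cohomology class by $\vartheta_{g,n}(u)$. This is a smooth function of $u$.

\subsection{The residue}

Let $\gl$ denote any of the maps to $\Mb_{g,n}$ which glue two markings $p_+,p_-$.

\begin{proposition}\label{residue}
For $v\in\NS^*(A)$,
\begin{align*}
8\pi\,\partial_v\vartheta_{g,n}={}&\gl_*\tr_v\vartheta_{g-1,n+2}
+\sum\gl_*\tr_v\big(\vartheta_{g_1,I_1\cup\{+\}}\cdot\vartheta_{g_2,I_2\cup\{-\}}\big)\\
&-2\sum_a\psi_a\,\iota_v^{(a)}\vartheta_{g,n}.
\end{align*}
The middle sum runs over the ordered stable splittings $g=g_1+g_2$, $\{1,\dots,n\}=I_1\sqcup I_2$.
\end{proposition}

\begin{proof}
We have $\partial_v\Theta_{g,n}=I(T_v)$ and $\la d\by,\zeta\ra=\sum_a\la dy_a,\zeta(\delta_a)\ra$. With \eqref{contraction} this gives
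\begin{equation}\label{transgression}
\partial_v\Theta_{g,n}=d\Xi-\frac1{4\pi}\sum_a\psi_a\,\iota^{(a)}_v\Theta_{g,n},
\qquad\Xi:=I(d^cq_{\widetilde Y\otimes v}).
\end{equation}
In particular $d\Xi$ is $P$-bounded. We compute the difference between $[d\Xi]$ and $d[\Xi]$.

\smallskip
\noindent{\bf (I) The polar part.}
In a chart, \eqref{nilp} and \eqref{dq} give
$$
d^cq_{\widetilde Y\otimes v}=F_0+\sum_e\Big(d^c\ell_e\;q_v(\zeta(\delta_e))
+\tfrac i2\,\ell_e\la Jv\xi(\delta_e),\zeta(\delta_e)\ra\Big),
$$
where $F_0$ has smooth coefficients. Insert the summand indexed by $e$ into \eqref{dual}. The terms with $w(\delta_e)\neq0$ have $\ell_e=O(Q)$, so their sum is $P$-bounded. Hence
$$
\Xi=\Xi'+\sum_ed^c\ell_e\wedge\Theta_e ,
$$
where $\Xi'$ is $P$-bounded and
$$
\Theta_e=\sum_{w(\delta_e)=0}e^{-2\pi i\la\cZ r,w\ra}\int D\zeta\;
e^{\la d(\by-\cZ r),\zeta\ra}\,q_v(\zeta(\delta_e)).
$$

The form $\Theta_e$ is closed by \eqref{dq}. If $w(\delta_e)=0$ then $r(\delta_e)=0$, so $\log t_e$ does not occur in $\cZ r$. The estimates of Lemma \ref{growth} now show that $\Theta_e$ is smooth across $D_e$, and $P$-bounded with respect to the other divisors alone. The Poincar\'e--Lelong formula gives
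$$
d[d^c\ell_e\wedge\Theta_e]=-\frac1{4\pi}[D_e]\wedge\Theta_e
$$
away from the other divisors. The cutoff argument extends this identity across them. Since $d\Xi'=d\Xi$ is $P$-bounded, we obtain
\begin{equation}\label{currents}
[d\Xi]=d[\Xi]+\frac1{4\pi}\sum_e[D_e]\wedge\Theta_e .
\end{equation}

\smallskip
\noindent{\bf (II) The form on the boundary.}
By \eqref{currents}, $\Theta_e|_{D_e}$ does not depend on the chart. We may compute it at a curve with a single node. Let $C'$ be the normalization, with new markings $p_\pm$. Let $L',\cZ',\Theta'$ be the objects attached to $C'$. If $C'$ is disconnected, we take direct sums for the first two and the product for the third.

In either case $L'$ has rank $N+1$ and $L=L'/(\delta_++\delta_-)$. Choose the $\mathsf b_j$ by joining cycles and paths on $C'$ at the node. The pairs $(m,\mu)$ occurring in $\Theta_e$ are exactly the absolute pairs for $C'$.

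A differential with no period on $\delta_e$ or on the $\delta_a$ specializes to a holomorphic differential on $C'$, and its integrals over the $\mathsf b_j$ specialize accordingly. So on $D_e$, the vector $\cZ r\in L\otimes\Lambda_\C$ is the image of $\cZ'r\in L'\otimes\Lambda_\C$. In particular the scalar factors in $\Theta_e$ and $\Theta'$ agree.

Let $\zeta'$ be the odd variables for $C'$, and $\zeta_\pm=\zeta'(\delta_\pm)$. Put $\Delta(\rho)=\int_ye^{\la dy,\rho\ra}$ for an odd covector $\rho$. This has top degree in $\rho$, and $\int D\rho\,\Delta(\rho)=1$. So it is the delta function for $\int D\rho$. By \eqref{contraction},
$$
f_v=\int D\rho\;q_v(\rho)\,e^{\la dy_+-dy_-,\rho\ra}.
$$
Therefore
\begin{align*}
\tr_v\,e^{\la dy_+,\zeta_+\ra+\la dy_-,\zeta_-\ra}
&=\int D\rho\;q_v(\rho)\,\Delta(\zeta_++\rho)\,\Delta(\zeta_--\rho)\\
&=q_v(\zeta_+)\,\Delta(\zeta_++\zeta_-).
\end{align*}
The vector $\delta_++\delta_-$ is part of a basis of $L'$. So the last factor reduces $\int D\zeta'$ to $\int D\zeta$, and no sign arises because $\Lambda$ has even rank. We conclude that
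$$
\Theta_e|_{D_e}=\tr_v\Theta' .
$$

\smallskip
\noindent{\bf (III) Passage to cohomology.}
In the disconnected case we must check that $\Theta'=\Theta_1\wedge\Theta_2$ represents the product of the two classes. Regard the $\Theta_i$ as forms on $\Mb_i\times S$ with values in local systems. Let $\chi$ be a closed test form on $\Mb_1\times\Mb_2\times S$. The form $\int_{\Mb_2}\Theta_2\wedge\chi$ is closed and compactly supported. It is smooth, by the bounds on derivatives along $S$ in Lemma \ref{growth}. So in $\int\Theta_1\wedge\Theta_2\wedge\chi$ we may replace $\Theta_1$ by a smooth representative of its class, and then do the same for $\Theta_2$.

Together, the gluing maps cover the normalized boundary with degree two. The proposition now follows from \eqref{transgression} and \eqref{currents}.
\end{proof}

\subsection{Comparison with the virtual class}

\begin{proposition}\label{limit}
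The series $\cC^A_{g,n}(\omega)$ converges absolutely, and
$$
\lim_{\varepsilon\to0}\vartheta_{g,n}(\varepsilon\kappa^{-1})=\cC^A_{g,n}(\omega).
$$
\end{proposition}

\begin{proof}
Work in range (b). For $\varepsilon>0$ we have $\partial_\sigma\Theta_{g,n}=dI(d^cq_{H_0})$. Both $I(d^cq_{H_0})$ and its differential are $P$-bounded by Lemma \ref{growth}. Hence $\vartheta_{g,n}(\varepsilon\kappa^{-1})$ is also the class of $\Theta_{g,n}(\varepsilon\kappa^{-1},1)$.

These last forms are $P$-bounded uniformly for $0\leq\varepsilon\leq1$. By dominated convergence their classes tend to the class of
$$
\Theta_{g,n}(0,1)=\Av\sum e^{2\pi i\omega(\beta)}\,s^*\varphi_{H_0}.
$$

Integrating $\varphi_{H_0}$ radially from infinity gives a primitive off the zero section. Cutting it off near the zero section, we get
$$
\varphi_{H_0}=\varphi_c+d\chi .
$$
Here $\varphi_c$ is a Thom form supported in the unit ball. The form $\chi$ and its derivatives are bounded by $e^{-\pi\|s\|^2}$ times a polynomial in $\|s\|$.

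In a chart, $ds=d(\by-\cZ m)$ has Poincar\'e norm $O(1+\|m\|^2)$. For fixed $m$, the vector $s$ runs through a translate of $\Lambda^N$, and the metric $H_0$ is smooth. By \eqref{gauss}, the sum of the Poincar\'e norms of the terms $e^{2\pi i\omega(\beta)}s^*\alpha$ is therefore bounded, for each of $\alpha=\varphi_c,\chi,d\chi$.

It follows that $d\chi$ contributes an exact current. It also follows that the contribution of $\varphi_c$, arranged according to $\beta$, converges absolutely in $L^1_{\rm loc}$. By Lemma \ref{zero} its class is $\sum_\beta e^{2\pi i\omega(\beta)}\cC_{g,n,\beta}$.
\end{proof}

\section{Main Theorem}

\subsection{The main statement}

The precise form of Theorem \ref{th1} is as follows.

\begin{theorem}\label{main}
There is a unique collection of classes $\cC_{g,n}(\omega,u)$, polynomial in $u\in\NS^*(A)$, such that $\cC_{g,n}(\omega,0)=\cC^A_{g,n}(\omega)$ and, for all $v\in\NS^*(A)$,
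\begin{equation}\label{hae}
\begin{aligned}
8\pi\,\partial_v\cC_{g,n}={}&\gl_*\tr_v\cC_{g-1,n+2}
+\sum\gl_*\tr_v\big(\cC_{g_1,I_1\cup\{+\}}\cdot\cC_{g_2,I_2\cup\{-\}}\big)\\
&-2\sum_a\psi_a\,\iota_v^{(a)}\cC_{g,n}.
\end{aligned}
\end{equation}
The coefficients are holomorphic on $\cK_A$, with Fourier expansions over the effective degrees. The completion $\widehat\cC^A_{g,n}(\omega):=\cC_{g,n}(\omega,\kappa^{-1})$ is the class of the current $[\Theta_{g,n}(\kappa^{-1})]$. For every isometry $\gamma$,
$$
j^*\,\widehat\cC^{A'}_{g,n}(\gamma\omega)=\det(j)^{g+n-1}\,\widehat\cC^A_{g,n}(\omega).
$$
\end{theorem}

\subsection{The proof}

Fix $\omega$. We first show that $\vartheta_{g,n}$ is a polynomial on the convex open set (a), by induction on $3g-3+n$. In Proposition \ref{residue} the two boundary terms are polynomials by induction. So a derivative of $\vartheta_{g,n}$ of sufficiently high order is obtained from a derivative of order one less by applying an operator $-\frac1{4\pi}\sum\psi_a\iota_v^{(a)}$. A product of more than $3g-3+n$ such operators is zero on cohomology. Hence all derivatives of high order vanish.

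Let $\cC_{g,n}(\omega,u)$ be this polynomial. It satisfies \eqref{hae} by Proposition \ref{residue}. Its value at $u=0$ is the Gromov--Witten series by Proposition \ref{limit}.

Conversely, \eqref{hae} expresses every Taylor coefficient at $u=0$ as a fixed polynomial expression in the Gromov--Witten series. This proves uniqueness. The series converge absolutely on the open tube $\cK_A$, hence locally uniformly. This gives the assertion about the coefficients.

It remains to prove the covariance. Write \eqref{explicit} for $(A,\omega)$ with $u=\kappa^{-1}$, and for $(A',\omega')$ with $u=\kappa'^{-1}$, in the same chart. The sums run over $(\Lambda\oplus\Lambda^*)^g$ and $(\Lambda'\oplus\Lambda'^*)^g$, and $\gamma$ is a bijection between these. By Lemma \ref{isometry}, corresponding terms satisfy
$$
\cZ'r'=j\cZ r,\qquad\la\cZ'r',w'\ra=\la\cZ r,w\ra ,
$$
where the primes now refer to $A'$. Since $j$ is flat,
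$$
j^*\vol\big(d(\by'-\cZ'r')\big)=\det(j)^N\vol\big(d(\by-\cZ r)\big).
$$
So the required identity holds for the forms, term by term. It therefore holds for the currents which they define, and for their classes. This proves Theorems \ref{main} and \ref{th1}. \hfill$\Box$

\subsection{Principally polarized abelian schemes}\label{principal}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\theta$ be the polarization, and $\dagger$ the Rosati involution, extended linearly to $R_\C$. Every $\omega\in\cK_A$ has the form $\theta\tau$ with $\tau=\tau^\dagger\in R_\C$. The unitary group consists of the matrices $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ over $R$ with
$$
a^\dagger c=c^\dagger a,\qquad b^\dagger d=d^\dagger b,\qquad a^\dagger d-c^\dagger b=1 .
$$
These relations say that $(m,\theta m')\mapsto(dm+cm',\theta(bm+am'))$ is an isometry. For this isometry, $j=c\tau+d$ and $\tau$ is sent to $M\tau=(a\tau+b)(c\tau+d)^{-1}$. Theorem \ref{main} gives the first assertion.

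For $\Gamma\in H^*(A^n)$, let $\widehat\cC_g(\Gamma)$ be the pushforward of $\Gamma\cdot\widehat\cC_{g,n}$ to $\Mb_{g,n}\times S$. The operator $j^*$ multiplies fibre integrals over $A^n$ by $\det(j)^n$. Hence
\begin{equation}\label{modular}
\widehat\cC_g(\Gamma)(M\tau)=\det(j)^{g-1}\,\widehat\cC_g(j^*\Gamma)(\tau).
\end{equation}

For $\mathcal X^k\to\cA_h$ the group is $Sp_{2k}(\Z)$ and $\tau$ lies in the Siegel half space. Here $\det j$ is the $2h$-th power of the $k\times k$ determinant of $c\tau+d$. So the series is the holomorphic part of a nearly holomorphic Siegel modular form, that is, a Siegel quasimodular form. Its anomaly equation is \eqref{hae}.

For $k=1$, completing a quasimodular form means replacing $G_2$ by $G_2+(8\pi\im\tau)^{-1}$ \cite{KZ}. Thus $8\pi\partial_{\theta^{-1}}$ is $d/dG_2$, and \eqref{hae} at $u=0$ is the equation conjectured in \cite[\S1.3]{Ob}.

The conjectures also allow $n=0$, but then everything vanishes. Indeed $\cC_{g,1}$ is pulled back from $\Mb_{g,1}\times S$, so its integral over the fibres of $A$ is zero. The dilaton equation then gives $\cC_{g,0}=0$. The boundary terms vanish because their integrands involve only $dy_+-dy_-$.
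\end{proof}

\begin{remark}
Suppose $h\geq2$ and $(g,n)=(1,1)$. Then $\cC_{1,1}$ comes from $\Mb_{1,1}\times S$, and $f_v$ restricts to zero on the diagonal. So the right side of \eqref{hae} vanishes, and
$$
\int_{\Mb_{1,1}}\cC^A_{1,1}=-\frac1{24}\,c_{h-1}(\Lie A)+\cdots\ \in H^{2h-2}(S,\C)
$$
is a holomorphic modular form with factor of automorphy $\det j$. Its other coefficients are virtual classes of loci where the fibre contains an elliptic curve.

With real multiplication by a field of degree $h$, this is a Hilbert modular form of weight $(2,\dots,2)$. For abelian surfaces with quaternionic multiplication over a complete Shimura curve, it is a modular form in three variables. It is nonzero in that case, and also over a Hilbert modular surface, because $c_1(\Lie A)\neq0$.
\end{remark}

\begin{remark}
The tautological projection of a cyc1e $z$ on $\cA_h$ is determined by the numbers $\int\bar z\,\lambda_hP(\lambda)$ on a smooth toroidal compactification, and $\lambda_h$ vanishes on the boundary \cite{CMOP}. If $z$ is homologically trivial on $\cA_h$, then the class of $\bar z$ comes from a resolution of the boundary \cite[8.2.8]{De}, so these numbers are zero. Thus the projection factors through cohomology. Corollary \ref{cor1} therefore also gives the projected statements considered in \cite{Ob}, in every genus.
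\end{remark}

\section{Appendix: a vanishing theorem for fibre powers}

We prove Theorem \ref{th2} by finding a quotient of the obstruction bundle whose top Chern class is zero. Vanishing of a similar kind, for loci of homomorphisms between abelian varieties, was observed in \cite{GL}. We apply Lemma \ref{zero} to $A^k$, so that now $V=(\F^\vee\otimes\Lie A)^{\oplus k}$.

\begin{lemma}\label{constant}
The theorem holds for $\beta=0$.
\end{lemma}

\begin{proof}
The virtual class is $c_{gh}(\E^\vee\otimes\Lie A)^k$. A resultant vanishes when both polynomials have the root zero. So $c_{gh}(\E^\vee\otimes\Lie A)$ lies in the ideal generated by $c_g(\E)$ and $c_h(\Lie A)$.

In the rational Chow ring, $c_h(\Lie A)=0$ by \cite[Proposition 1.2]{vdG}. Mumford's relation $c(\E)c(\E^\vee)=1$ on $\Mb_{g,n}$ \cite[\S5]{Mu2} gives $c_g(\E)^2=0$. The lemma follows.
\end{proof}

Let $\cQ$ be a connected component of the stack of tuples $(P,P',\alpha_1,\dots,\alpha_k)$. Here $P,P'$ are polarized abelian varieties of dimensions $d,d'$, and the $\alpha_\nu:P'\to P$ are homomorphisms. Locally $\cQ$ is cut out, in a product of two Siegel spaces, by the condition that $k$ given lattice maps respect the Hodge filtrations. This is the vanishing of a section $s_\cQ$ of
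$$
V_\cQ=(\Lie P'\otimes\Lie P)^{\oplus k}.
$$

Write the nearby Hodge filtrations as graphs over those at a given point of $\cQ$. In these coordinates the equations are linear, so $\cQ$ is smooth. The derivative of $s_\cQ$ is given by Kodaira--Spencer maps. It embeds the normal bundle of $\cQ$ as an algebraic subbundle of $V_\cQ$. Let $O$ be the quotient.

\begin{lemma}\label{count}
Suppose $k\geq3$, $1\leq d\leq kd'$ and $1\leq d'\leq kd$. Then the top Chern class of $O$ is zero in $CH^*(\cQ)_\Q$.
\end{lemma}

\begin{proof}
We have
$$
\operatorname{rank}O-\dim\cQ=kdd'-\frac{d(d+1)}2-\frac{d'(d'+1)}2 ,
$$
and it suffices to show that this is positive. By symmetry assume $d\leq d'\leq kd$. The expression is concave in $d'$. Its values at the two endpoints are
$$
d\big((k-1)d-1\big)\qquad\text{and}\qquad\tfrac{k+1}2\,d\big((k-1)d-1\big),
$$
and both are positive.
\end{proof}

Now suppose $\beta\neq0$, and put $M=\Mb_{g,n}(A^k/S,\beta)$. For a point $f=(f_1,\dots,f_k)$ of $M$, let $P'\subset A_s^k$ be the abelian subvariety generated by the differences of points of $f(C)$. Let $P\subset A_s$ be the sum of its $k$ projections, and let $\alpha_\nu:P'\to P$ be these projections. The dimensions satisfy the inequalities of Lemma \ref{count}.

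We polarize $P$ by restriction. The class $f_*[C]\in H_2(P')$ polarizes the dual of $P'$, and we give $P'$ the inverse polarization, multiplied by an integer. There is a surjection
$$
\varpi:V_f\longrightarrow(\Lie P'\otimes\Lie P)^{\oplus k}.
$$
It is induced by the dual of $f^*:H^0(P',\Omega^1)\to\F_C$ and by the orthogonal projection $\Lie A\to\Lie P$.

The image of $H_1(C,\Q)\to\Lambda_\Q^k$ is locally constant on $M$. So over any smooth connected variety $T\to M$ these data form algebraic families. They give a morphism $T\to\cQ$ and a surjection of bundles $V_T\to O_T$.

\begin{lemma}\label{cone}
Let $\mathfrak C\subset V|_M$ be the normal cone of $M\to W$. For every point $f$ of $M$, the points of $\mathfrak C_f$ map to zero in $O$.
\end{lemma}

\begin{proof}
Work near $f$ in $\cE$. On a nearby smooth curve, let $K$ be the kernel of $H_1(C,\Q)\to H_1(P',\Q)$. It contains the vanishing cycles. It is a symplectic subspace, because $f_*[C]$ is nondegenerate on $H^1(P')$.

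Choose rational symplectic bases adapted to the decompositions
$$
H_1(C,\Q)=K^\perp\oplus K,\qquad\Lambda_\Q=H_1(P,\Q)\oplus H_1(P,\Q)^\perp ,
$$
with the vanishing cycles in the span of the $\mathsf a$-cycles. Formulas \eqref{nilp} and \eqref{section} remain valid for rational bases.

Let $Z_1$ be the leading $d'\times d'$ block of the period matrix of $C$, and $\Omega_1$ the leading $d\times d$ block of the period matrix of $A$. By \eqref{nilp}, $Z_1$ has no logarithmic terms. So $(Z_1,\Omega_1)$ is a holomorphic map from a neighbourhood of $f$ in $\cE$ to the product of the Siegel spaces. At the points of $M$ both period matrices are block diagonal, and this map is the period map of $(P',P)$.

For each of the $k$ factors, the periods $m_j,l_j$ lie in $H_1(P,\Q)$ for $j\leq d'$, and vanish for $d'<j\leq g$. Hence
$$
s_j=l_j-\sum_{i\leq d'}Z_{ji}m_i\ \in\ \Lie A=\C^h\qquad(j\leq d').
$$
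The first $d$ coordinates of these vectors depend only on $Z_1$ and $\Omega_1$. They are precisely the components of $s_\cQ(Z_1,\Omega_1)$. Along $M$, taking these $kdd'$ coordinates is the map $\varpi$.

By functoriality of normal cones, $\varpi$ carries $\mathfrak C_f$ into the normal space of $\cQ$. That space is the kernel of $V_\cQ\to O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{constant} we may suppose $\beta\neq0$. The virtual class is the intersection of $[\mathfrak C]$ with the zero section of $V$ \cite{BF}.

Take an irreducible component of $\mathfrak C$. Choose a smooth variety $T$ which is proper and generically finite over the closure of its image in $M$. A multiple of the component is then the pushforward of a cycle on $V_T$ lying over $\mathfrak C$. By Lemma \ref{cone}, this cycle is supported on the subbundle $\ker(V_T\to O_T)$. Its intersection with the zero section is therefore divisible by the top Chern class of $O_T$. That class vanishes by Lemma \ref{count}.
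\end{proof}

\begin{remark}
For $k=2$, Lemma \ref{constant} still holds, and so does Lemma \ref{count} when $d,d'\geq2$. Only the components with $d=1$ or $d'=1$ can then have a nonzero virtual class.
\end{remark}

\end{document}
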